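\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\St}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\vs}{\varsigma}
\newcommand{\mom}{\mathfrak m}
\newcommand{\bj}{\mathbf j}
\newcommand{\bl}{\mathbf l}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title{From KdV back to FPU: exponentially long metastability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the periodic Fermi--Pasta--Ulam chain with a large number $N$ of particles, for long-wave data of specific energy of order $N^{-4}$. The profile has arbitrary size and contains an arbitrarily weak Gaussian noise of Gevrey regularity. We prove that, with probability tending to one, the chain stays near the isospectral torus of the two Hill operators attached to the profile up to time $\exp(N^a)$, for some $a>0$. During this time the energy remains in a packet of low modes and the recurrences persist. Finally, the motion is exponentially close to a quasi-periodic one, whose frequencies are asymptotically those of two KdV equations.
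\end{abstract}

\section{Introduction and results}

The periodic Fermi--Pasta--Ulam (FPU) chain \cite{FPU} has Hamiltonian $\sum_{n\in\Z/N\Z}\big(p_n^2/2+V(q_{n+1}-q_n)\big)$. In terms of the strains $r_n=q_{n+1}-q_n$, its equations are
\be\label{fpu}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}).
\ee
We assume that $V$ is analytic near $0$ and that $V(r)=r^2/2-r^3/6+O(r^4)$. Up to rescaling, this covers every analytic potential with $V''(0)>0$ and $V'''(0)\ne0$, in particular the $\alpha$ and $\alpha+\beta$ models. The data are samples of two smooth functions of zero mean on $\mathbb T=\R/\Z$:
\be\label{data}
r_n(0)=N^{-2}\alpha(n/N),\qquad p_n(0)=N^{-2}\beta(n/N).
\ee
We associate with them the two Hill operators
\[
H_\pm=-\frac{d^2}{dx^2}+u^\pm,\qquad u^\pm=\alpha\pm\beta .
\]
For the Toda lattice, $V(r)=e^{-r}+r-1$, Bambusi, Kappeler and Paul \cite{BKP} showed that the spectra of these operators give the large $N$ limit of the integrals of motion. For a general $V$ these integrals are lost, and the FPU problem asks how long the chain remembers them.

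Two KdV equations describe the solution for times of order $N^3$ \cite{SW,BP}; see also \cite{HJ}. For small profiles, Bambusi and Maspero \cite{BM} proved that the energy stays in the low modes for times of order $N^4$, which is the longest time recorded in the survey \cite{BCM}. A recent comparison with Toda treats packets at finite total energy \cite{BP2}. Numerical experiments suggest stretched exponential lifetimes at low energy \cite{BGP,BeP}. However, Nekhoroshev's theorem for the chain \cite{HK} has an exponent of order $1/N$ and gives nothing as $N\to\infty$. Here we obtain a stretched exponential time with an exponent independent of $N$, for typical profiles of any size.

The KdV equation $u_t=-u_{xxx}+6uu_x$ has Hamiltonian $\mathcal K(u)=\int_{\mathbb T}(u_x^2/2+u^3)\,dx$. On functions of zero mean it has global Birkhoff coordinates $z_n(u)=\overline{z_{-n}(u)}$ \cite{KP}. The Hamiltonian depends only on the actions $I_n=|z_n|^2$, $n\ge1$, and its frequencies are $\omega_n^{\rm KdV}=\partial\mathcal K/\partial I_n$. Two potentials have the same actions exactly when their Hill operators are isospectral.

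Let $\alpha_0,\beta_0$ be any real analytic functions of zero mean, for instance a single sine wave. Fix $\nu>0$, $b>0$ and $0<\theta<1/10$, and put
\be\label{noise}
\alpha=\alpha_0+\nu\sum_{n\ge1}e^{-bn^\theta}(g_n\cos2\pi nx+g_n'\sin2\pi nx),
\ee
with independent standard Gaussian variables $g_n,g_n'$. Define $\beta$ from $\beta_0$ with an independent copy of the noise. For $|j|\le N/2$ the energy of the $j$th mode is $E_j=(|\hat r_j|^2+|\hat p_j|^2)/2$, where $\hat r,\hat p$ are the unitary discrete Fourier transforms. The total energy is of order $N^{-3}$. Our main result is the following.

\begin{theorem}\label{main}
Let $a=10^{-6}\theta$, $\eta>0$ and $0<b'<b$. There are $C$ and $N_0$ such that, for each $N\ge N_0$, the following holds on an event of probability at least $1-\eta$. For all
\[
|t|\le\exp(N^a)
\]
the solution of \eqref{fpu}, \eqref{data} exists, there are potentials $u_t^\pm$ isospectral to $u^\pm$ with
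\be\label{iso}
\max_n\big|N^2\big(r_n(t)\pm p_n(t)\big)-u_t^\pm(n/N)\big|\le N^{-1/30},
\ee
and
\be\label{packet}
E_j(t)\le CN^{-3}\big(e^{-2b'|j|^\theta}+e^{-N^a}\big),\qquad |j|\le N/2 .
\ee
\end{theorem}

Thus there is no equipartition before time $\exp(N^a)$. The recurrences last just as long.

\begin{corollary}\label{rec}
For every $\delta>0$ there is $c>0$ such that, for large $N$, on the same event, and for every $t_*\le\exp(N^a)$, the set of $t\in[0,t_*]$ at which
\[
\max_n N^2\big(|r_n(t)-r_n(0)|+|p_n(t)-p_n(0)|\big)\le\delta
\]
has measure at least $ct_*$.
\end{corollary}

Our second theorem describes the motion along the isospectral torus.

\begin{theorem}\label{qp}
On the same event there are real numbers
\[
\omega_{\pm n}=48\pi N^2n-\omega_n^{\rm KdV}(u^\pm)+O(N^{-1/30}),\qquad n\ge1,
\]
such that \eqref{iso} holds for the potentials defined by $z_n(u_t^\pm)=e^{\pm i\omega_{\pm n}t/(24N^3)}z_n(u^\pm)$. Moreover, for $|t|\le\exp(N^a)$ the solution is within $\exp(-N^a)$ of a quasi-periodic function with frequencies $\omega_j/(24N^3)$, $0<|j|\le N^{10^{-5}}$.
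\end{theorem}

The exponents are not optimized. The noise can be as weak as one likes, but the proof needs it, so nothing is claimed for a prescribed profile. Nor do we treat infinite times, or specific energies independent of $N$.

\section{Proofs}

Throughout,
\[
\sigma_j=b|j|^\theta,\qquad K=\lfloor N^{10^{-5}}\rfloor,\qquad T=\exp(K^{\theta/7}),
\]
$N$ is large, and $c,C$ are positive constants independent of $N$.

The idea is to restrict the Hamiltonian to the pairs of $K$-gap potentials. There it is a perturbation of KdV which is smaller than a high power of $1/K$, and we show that invariant tori fill almost all of the Gaussian measure. These tori solve the full chain up to exponentially small errors. We then prove that the linearization of the full chain along them grows at most polynomially. This last step needs no small divisor condition on the high modes.

\subsection{Birkhoff and Gauss}

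Let $\Lambda=\{j\ne0:-N/2<j\le N/2\}$. Put $\lambda_j=2N\sin(\pi|j|/N)$ for $j\in\Lambda$ and $\lambda_j=0$ otherwise, and let $x_n=(n+\frac12)/N$. States of zero mean are parametrized by complex amplitudes $(w_j)_{j\in\Lambda}$:
\[
N^2r_n=R(x_n),\qquad R(x)=\operatorname{Re}\sum_j\sqrt{\lambda_j}\,w_je^{2\pi ijx},\qquad
N^2p_n=\operatorname{Re}\sum_j\sgn(j)\sqrt{\lambda_j}\,w_je^{2\pi ijn/N}.
\]
In the time $\tau=t/(24N^3)$, equations \eqref{fpu} become $\dot w_j=i\,\partial H/\partial\bar w_j$, with
\[
H=24N^2\sum_j\lambda_j|w_j|^2+\frac{48}N\sum_nW(R(x_n)),\qquad W(R)=N^6V(N^{-2}R)-\frac{N^2R^2}2 .
\]
The means of the samples \eqref{data} are exponentially small but not zero; we deal with them in Section \ref{end}.

We regard $H$ as a Hamiltonian on
\[
E=\Big\{(w_j)_{j\in\Z\setminus0}:\ \|w\|^2=\sum|j|^5|w_j|^2<\infty\Big\},
\]
so that the modes outside $\Lambda$ are frozen. In the complexification $E_\C$, the variables $w_j$ and $\bar w_j$ are independent. We label them by $\bj=(j,\vs)$, with $\vs=+$ and $\vs=-$ respectively. The rotation $e^{i\ph}$ multiplies the component $\bj$ by $e^{i\vs\ph_j}$, and the translation $\mathsf T_x$ is the rotation with $\ph_j=2\pi jx$.

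We identify $w\in E$ with the pair of $H^2$ potentials $u^\pm=\sum_{\pm j>0}\sqrt{2\pi|j|}\,(w_je^{2\pi ijx}+\bar w_je^{-2\pi ijx})$. Let $\tilde H$ be obtained from $H$ by replacing $N^{-1}\sum_nW(R(x_n))$ with $\int_{\mathbb T}W(R)\,dx$. It is invariant under every $\mathsf T_x$. We have $W=-R^3/6+O(N^{-2})$ and, for all $j$,
\be\label{disp}
24N^2\lambda_j=48\pi N^2|j|-(2\pi|j|)^3+O(|j|^5N^{-2}).
\ee
Also $R=(u^++u^-)/2+O(N^{-2}\|w\|)$ in $L^2$. Hence, uniformly on bounded subsets of $E_\C$,
\be\label{exp}
\tilde H=48\pi N^2\sum|j|w_j\bar w_j-\mathcal K(u^+)-\mathcal K(u^-)+\mathcal M+O(N^{-2}),
\ee
where $\mathcal M=-3\int u^+u^-(u^++u^-)\,dx$.

Define $\Phi(w)=(z_j)$ by $z_j=z_j(u^\pm)$ for $\pm j>0$, and put $\Psi=\Phi^{-1}$ and $I_j=z_j\bar z_j$. We use the following known facts.
\begin{itemize}
\item[(B1)] $\Phi$ is a symplectic real analytic diffeomorphism of $E$, with $d\Phi(0)=\mathrm{id}$. On each of the two components it preserves $\sum|j||w_j|^2$, and therefore commutes with translations \cite{KP}.
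\item[(B2)] $\Phi-\mathrm{id}$ and $\Psi-\mathrm{id}$ are real analytic from $E$ into the space where $\sum|j|^7|z_j|^2<\infty$ \cite{KST}; see also \cite[Section 2]{KM}.
\item[(B3)] $\mathcal K(u^+)+\mathcal K(u^-)=\sum(2\pi|j|)^3I_j-h^*(I)$, where $h^*$ is analytic near the positive cone of $\ell^2$. Its Hessian is $6\,\mathrm{id}$ plus a compact operator, and equals $6\,\mathrm{id}$ at $I=0$; see \cite{KMMT} and \cite[Theorem 1.2(iv)]{KM}.
\end{itemize}
We set $h_0(I)=\sum\big(48\pi N^2|j|-(2\pi|j|)^3\big)I_j+h^*(I)$. We call $z$ \emph{nondegenerate} if $d^2h^*(I(z))$ is invertible on $\ell^2$.

Let $\mu$ be the law of the noise in the coordinates $w$. Under $\mu$ the $w_j$ are independent circular complex Gaussian variables of variance $v_j=\nu^2e^{-2\sigma_j}/(2\pi|j|)$. The measure is carried by the separable Banach space
\[
\X=\X_b=\{w:\ |j|^{1/4}e^{\sigma_j}|w_j|\to0\},
\]
with the corresponding supremum norm. Its Cameron--Martin space is $\mathcal H=\{w:\sum|w_j|^2/v_j<\infty\}$.

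\begin{lemma}\label{gauss}
For every $b>0$, $\Phi$ is a real analytic diffeomorphism of $\X_b$. Moreover $\Phi_*\mu$ is absolutely continuous with respect to $\mu$, and $\mu$-almost every $z$ is nondegenerate.
\end{lemma}

\begin{proof}
Let $f$ be $\Phi-\mathrm{id}$ or $\Psi-\mathrm{id}$, and fix $w^*\in\X$. There is $\varrho>0$ such that $f$ is holomorphic and bounded, in the norm of (B2), on the ball of radius $3\varrho$ about $w^*$ in $E_\C$. Take a finitely supported $w^\circ$ with $\|w^\circ-w^*\|<\varrho$. Then take $x_0>0$ such that $\|\mathsf T_xw^\circ-w^\circ\|<\varrho$ for all complex $|x|\le x_0$.

Let $f_n$ be the $n$th Taylor coefficient of $f$ at $w^\circ$, viewed as a symmetric $n$-linear map. Replacing $w^\circ$ by $\mathsf T_xw^\circ$ multiplies the entry $f_n[e_{\bj_1},\dots,e_{\bj_n}]_\bj$ by $e^{2\pi imx}$, where $m=\vs j-\sum\vs_ij_i$. This holds for real $x$ by (B1), hence for complex $x$. Cauchy's estimate at $x=\pm ix_0$ gives
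\[
\big|f_n[e_{\bj_1},\dots,e_{\bj_n}]_\bj\big|\le C(e/\varrho)^n\,|j|^{-7/2}e^{-2\pi x_0|m|}\prod_i|j_i|^{5/2}.
\]
The sequence $g(m)=(1+|m|)^{9/4}e^{-b|m|^\theta}$ satisfies $g*g\le Cg$, because $(x+y)^\theta\le x^\theta+\theta y^\theta$ for $x\ge y\ge0$. Therefore
\[
|f_n[y,\dots,y]_\bj|\le C'(C/\varrho)^n\|y\|_\X^n\,|j|^{-5/4}e^{-\sigma_j},
\]
where only $C'$ depends on $w^\circ$. The sequence $|j|^{-5/4}e^{-\sigma_j}$ belongs to $\mathcal H$. Choosing $w^\circ$ close enough to $w^*$ in $\X$, we see that $f:\X\to\mathcal H$ is analytic at $w^*$. This proves the first assertion.

Ramer's theorem \cite{R} says that a homeomorphism $\mathrm{id}+f$ of $\X$, with $f:\X\to\mathcal H$ of class $C^1$, preserves the null sets of $\mu$ under two conditions: $df|_{\mathcal H}$ is continuous with values in the Hilbert--Schmidt operators, and $\mathrm{id}+df$ is invertible on $\mathcal H$. The first holds because restriction maps $\mathcal L(\X,\mathcal H)$ boundedly into the Hilbert--Schmidt operators on $\mathcal H$. The second holds because $\mathrm{id}+df$ is invertible on $\X$ and $df$ has range in $\mathcal H$.

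By (B3), the degenerate points are locally the zeros of an analytic function, namely the determinant of a finite Schur complement. This function is not identically zero: by the analytic Fredholm theorem, $sz$ is nondegenerate for all real $s$ outside a discrete set. So each zero lies in one of countably many sets $\{g=0,\ \partial g\ne0\}$, where $g$ is an iterated partial derivative of the determinant and $\partial$ is one more partial derivative. These sets are null by Fubini's theorem.
\end{proof}

\subsection{Tori}

Fix a nondegenerate $z^*\in\X$ and a small $\kappa>0$; constants may now depend on them. Define a neighbourhood of $z^*$ in $\X$ by
\[
\mathcal B=\big\{z\in\X:\ \big||z_j|-|z_j^*|\big|\le\kappa e^{-\sigma_j}\text{ for all }j\big\}.
\]
Put $m_j=|z_j^*|+2\kappa e^{-\sigma_j}$ and $M_j=|z^*_j|+3\kappa e^{-0.9\sigma_j}$. Since $\theta<1/10$, there are $c_0>0$ and $J$ such that
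\be\label{ratio}
m_j/M_j\le e^{-c_0\sigma_j}\ \text{ for all }j,\qquad m_j/M_j\le e^{-(\theta+c_0)\sigma_j}\ \text{ for }|j|>J .
\ee
Let $\mathcal N$ be a bounded neighbourhood in $E_\C$ of the compact torus $\{e^{i\ph}z^*\}$, independent of $\kappa$. We choose it so that $\Psi$, $d\Psi^{-1}$ and $h^*$ are holomorphic there and bounded together with two derivatives.

Let $\Pi$ be the projection onto the modes $|j|\le K$, let $\mu_K=\Pi_*\mu$, and let $G$ be the restriction of $\tilde H\circ\Psi$ to $\Pi E$. We write $X_f$ for the Hamiltonian vector field of $f$, and
\[
\St=\{\ph\in(\C/2\pi\Z)^{2K}:|\operatorname{Im}\ph_j|<c_0\sigma_j\},\qquad \ph^x=(\ph_j+2\pi jx)_j .
\]

\begin{theorem}\label{kam}
If $\kappa$ is small, there are compact sets $\mathcal T\subset\Pi E$ with $\mu_K(\Pi\mathcal B\setminus\mathcal T)\to0$ as $N\to\infty$, and with the following property. Every point of $\mathcal T$ is the value, at a real point, of a holomorphic map $Z:\St\to\mathcal N\cap\Pi E_\C$ which is real for real $\ph$ and satisfies, for some $\xi\in I(\Pi\mathcal B)$ and $\omega\in\R^{2K}$:
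\begin{itemize}
\item[(a)] $\omega\cdot\partial_\ph Z=X_G(Z)$, $\ Z(\ph^x)=\mathsf T_xZ(\ph)$, and $|\omega-\nabla h_0(\xi)|_\infty\le N^{-1/2}$;
\item[(b)] for real $\ph$, $\|Z(\ph)-e^{i\ph}\sqrt\xi\|\le CN^{-1/20}$ and $|Z_j(\ph)|\le m_j$;
\item[(c)] for $\ph\in\St$ and real $|\tau|\le2T$, the differential $S(\tau,\ph)$ at $Z(\ph)$ of the time $\tau$ flow of $G$ has norm at most $T^{10}$.
\end{itemize}
\end{theorem}

The proof is a variant of Arnold's scheme \cite{A}. The only parameters are the initial actions, as in \cite{Bo1,BFG}. The modes become tangential progressively, an idea used in \cite{P,BGR} for very rapidly decreasing amplitudes. For measure estimates with external parameters see \cite{BCGP}.

The difficulty is that modes of amplitude $\eps$ move the frequencies only by $\eps^2$. What saves the scheme is that KdV has no nontrivial resonance of order at most four. The terms that cannot yet be removed therefore have size about $\eps^5$, which is less than the square of the divisors.

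\step{Step 1: domains.} For $k\in\Z^{2K}$ put $\mom(k)=\sum jk_j$ and $|k|_\sigma=\sum\sigma_j|k_j|$. We say that $k$ has $|k_j|$ \emph{legs} at $j$. For $\delta>0$,
\be\label{entropy}
|k|_\sigma\ge b|\mom(k)|^\theta,\qquad \sum_ke^{-\delta|k|_\sigma}=\prod_j\coth(\delta\sigma_j/2)\le\exp(C\delta^{-1/\theta}).
\ee
Define
\begin{gather*}
\eps_0=N^{-1/4},\quad\eps_{n+1}=\eps_n^{1.01},\quad\ell_n=\log(1/\eps_n),\quad\rho_n=\eps_n^{2.35},\\
\delta_n=\ell_n^{-\theta/2},\quad s_n=\sum_{i\ge n}\delta_i,\quad R_{n,j}=\max(\eps_n,M_je^{s_n\sigma_j}).
\end{gather*}
Note that $s_0\to0$ as $N\to\infty$. We write $x\lesssim y$ if $x\le K^{10}\exp(C\ell_n^{1-\theta/4})\,y$. For large $N$ this factor is at most $\eps_n^{-0.0005}$, for every $n$.

We shall construct compact sets $I(\Pi\mathcal B)=\Xi_0\supset\Xi_1\supset\cdots$. Write $(z,\zeta)$ for the points of $\Pi E_\C$, so that $I_j=z_j\zeta_j$. For $-4\le m\le2$ let
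\[
D_n^m=\big\{\operatorname{dist}_\infty(I,\Xi_n)<2^m\rho_n,\quad|z_j|,|\zeta_j|<e^{m/\ell_n}R_{n,j}\ \text{ for all }j\big\}.
\]
Then $D_{n+1}^2\subset D_n^{-4}$. Also $D_0^2\subset\mathcal N$ for small $\kappa$ and large $N$. Indeed, $R_{0,j}\le\eps_0+Ce^{-0.8\sigma_j}$ controls the tail. For each fixed $j$, the conditions defining $D^2_0$ force $(z_j,\zeta_j)$ to approach the real circle of radius $|z_j^*|$ as $\kappa\to0$ and $N\to\infty$.

Let $f$ be holomorphic on $D_n^m$, $|m|\le2$, with supremum $\|f\|$. We need two estimates.

First, let $f_k$ be its Fourier components under rotations, so that $f_k\circ e^{i\ph}=e^{ik\cdot\ph}f_k$. At a point of $D_n^m$ where $|z_j|,|\zeta_j|\le q_je^{m/\ell_n}R_{n,j}$ with $q_j<1$,
\be\label{fourier}
|f_k|\le\|f\|\prod_jq_j^{|k_j|}.
\ee
To see this, multiply $z_j$ and divide $\zeta_j$ by a number close to $q_j^{-\sgn k_j}$, which does not change $I$. The mean $f_0$ is a holomorphic function of $I$ on the whole $2^m\rho_n$-neighbourhood of $\Xi_n$, since $|I_j|\le(1-c)R_{n,j}^2$ there.

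Second, on $D_n^{m-1}$ we have
\be\label{cauchy}
|(z_j\partial_{z_j}-\zeta_j\partial_{\zeta_j})f|\le\ell_n\|f\|,\qquad|\partial_{z_j}f|+|\partial_{\zeta_j}f|\le C\ell_nR_{n,j}\|f\|/\rho_n .
\ee
These are Cauchy estimates for a complex rotation of size $1/\ell_n$, and for an increment $c\rho_n/(\ell_nR_{n,j})$ of one coordinate; recall that $\rho_n\le R_{n,j}^2$. The first quantity is $|\dot I_j|$ along the flow $\phi^s$ of $f$. Hence $\phi^s$ maps $D_n^{m-2}$ into $D_n^{m-1}$ for all \emph{complex} $|s|\le s_*=c\rho_n/(\ell_n^2\|f\|)$. If $s_*\ge2$ and $g$ is holomorphic on $D_n^{m-1}$, scalar or vector valued, Cauchy's estimate in $s$ gives
\be\label{flow}
\|\partial_s(g\circ\phi^s)\|\le2\|g\|/s_*\quad\text{on }D_n^{m-2},\quad|s|\le1 .
\ee

\step{Step 2: the iteration.} We construct holomorphic symplectic maps $\Gamma_n:D_n^0\to D_0^1$, real and commuting with translations, such that
\be\label{ind}
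G\circ\Gamma_n=h_n(I)+P_n,\qquad\|P_n\|\le\eps_n^{4.9},\qquad h_{n+1}=h_n+g_n,
\ee
where $g_n$ is the mean of $P_n$. On the $\rho_n/2$-neighbourhood of $\Xi_n$ we shall then have
\be\label{gn}
|\partial_jg_n|\le C\eps_n^{2.55},\qquad|\partial_i\partial_jg_n|\le C\eps_n^{0.2}.
\ee

To start, note that $\mathcal M$ has zero mean along the flow $(u^+(\cdot+s),u^-(\cdot-s))$, because $u^\pm$ have zero mean. By (B1) this flow is $z_j\mapsto e^{2\pi i|j|s}z_j$, and it preserves $\Pi E$. Put
\[
F_{-1}(z)=\frac1{24N^2}\int_0^1s\,\mathcal M\circ\Psi\big((e^{2\pi i|j|s}z_j)_j\big)\,ds\qquad(z\in\Pi E).
\]
The derivative of $48\pi N^2\sum|j|I_j$ along $X_{F_{-1}}$ is $-\mathcal M\circ\Psi$. Let $\Gamma_0$ be the time one flow of $F_{-1}$. On $D_0^2$ we have $\|F_{-1}\|\le CN^{-2}$, so $s_*\ge N^{1.4}$. Thus \eqref{exp} and \eqref{flow} give $\|P_0\|\le CN^{-1.4}\le\eps_0^{4.9}$.

Assume \eqref{ind} at stage $n$, and drop the index from $\eps,\ell,\delta,P$. Call $j$ \emph{normal} if $M_je^{s_n\sigma_j}\le\eps_{n+1}$, and \emph{tangential} otherwise. Since $M_j$ is comparable to $e^{-0.9\sigma_j}$,
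\be\label{zones}
\sigma_j\ge\ell\ \text{ for normal }j,\qquad\sigma_j\le1.13\,\ell\ \text{ for tangential }j .
\ee
Split $k=k'+k''$ into its tangential and normal parts, and put
\[
\mathcal Z_n=\{k\ne0:\ \mom(k)=0,\ |k''|_1\le4,\ |k'|_\sigma\le\ell/\delta\}.
\]
By \eqref{entropy} with $\ell^{-3\theta/4}$ in place of $\delta$, we have $\#\mathcal Z_n\lesssim1$. Define
\[
\Xi_{n+1}=\{\xi\in\Xi_n:\ |k\cdot\nabla h_{n+1}(\xi)|\ge\eps^{2.3}\text{ for all }k\in\mathcal Z_n\}.
\]
The Hessian of $h_{n+1}$ is bounded by \eqref{gn}, and $\rho_{n+1}=\eps^{2.3735}$. So these divisors are at least $\eps^{2.3}/2$ on $D_{n+1}^2$.

Write $P=g_n+P^\sharp+P^\flat$, where $P^\sharp$ is the sum of the Fourier components $P_k$ with $k\in\mathcal Z_n$. Translation invariance gives $P_k=0$ unless $\mom(k)=0$. On $D_{n+1}^2$ we can use \eqref{fourier} with $q_j=2\eps^{0.01}$ for normal $j$ and, by \eqref{zones}, with $q_j=e^{-\delta\sigma_j/2}$ for tangential $j$. Each term of $P^\flat$ has at least five normal legs, or has $|k'|_\sigma>\ell/\delta$. So \eqref{entropy} gives, on $D_{n+1}^2$,
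\[
\sum_{k\in\mathcal Z_n}\|P_k\|\lesssim\eps^{4.9},\qquad\|P^\flat\|\lesssim\eps^{4.9}(\eps^{0.05}+e^{-\ell/4})\lesssim\eps^{4.95}.
\]
Let $F_n=\sum_{k\in\mathcal Z_n}P_k/(ik\cdot\nabla h_{n+1}(I))$. Then $\|F_n\|\lesssim\eps^{2.6}$ on $D^2_{n+1}$, and its flow $\phi_n^s$ has $s_*\ge\eps^{-0.2}$. The derivative of $h_{n+1}$ along this flow is $-P^\sharp$. With $\Gamma_{n+1}=\Gamma_n\circ\phi_n^1$ we get
\[
P_{n+1}=P^\flat\circ\phi_n^1+\int_0^1(P^\sharp\circ\phi_n^1-P^\sharp\circ\phi_n^s)\,ds .
\]
By \eqref{flow}, $\|P_{n+1}\|\lesssim\eps^{4.95}+\eps^{5.1}$. Hence $\|P_{n+1}\|\le\eps^{4.949}=\eps_{n+1}^{4.9}$, which closes the induction.

\step{Step 3: the excluded actions.} Let $k\in\mathcal Z_n$, and suppose first that $k'=0$. The values of $\nabla h^*$ on $\Xi_0$ lie in a compact subset of $\ell^2$ independent of $N$. By \eqref{gn} and \eqref{zones}, for normal $j$ we therefore have
\[
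\partial_jh_{n+1}=48\pi N^2|j|-(2\pi|j|)^3+o(1)\quad\text{on }\Xi_n .
\]
If $\sum|j|k_j\ne0$, the divisor is at least $N^2$, since $K^3\ll N^2$. Otherwise $\sum_{j>0}jk_j=\sum_{j<0}jk_j=0$. Each sign of $j$ then carries either no leg or at least three, so all legs have the same sign of $j$. Record each leg as the integer $|j|\sgn k_j$. We get three or four nonzero integers $n_i$ with sum zero, no two of them opposite. Then $\sum n_i^3$ equals $3n_1n_2n_3$ or $-3(n_1+n_2)(n_1+n_3)(n_2+n_3)$, which is not zero. The divisor is at least $1$, and such a $k$ excludes nothing.

Suppose now that $k'\ne0$. Multiply each $g_i$, $i\le n$, by a real cutoff equal to $1$ near $\Xi_i$, supported in its $\rho_i/2$-neighbourhood, and with partial derivatives of order $p\le2$ bounded by $C\rho_i^{-p}$. A product mollifier gives such a cutoff with $C$ independent of $K$. We obtain a function $\hat h$ on the convex set $\Xi_0$, equal to $h_{n+1}$ near $\Xi_n$, with $\|d^2\hat h-d^2h_0\|\le CK\eps_0^{0.2}$.

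Put $A=d^2h^*(I(z^*))$ and $c_A=\|A^{-1}\|^{-1}$. For small $\kappa$ and large $N$, $\|d^2\hat h-\Pi A\Pi\|\le c_A/20$ on $\Xi_0$. The operator $A-6\,\mathrm{id}$ is compact, any given mode is tangential for large $N$, and $|k|_2\le5|k'|_2$. Hence the tangential part of $Ak$ is $Ak'+o(|k'|_2)$. Let $\mathbf e$ be the unit vector in the direction of this tangential part. Then
\[
\partial_{\mathbf e}(k\cdot\nabla\hat h)\ge c_A/2\quad\text{on }\Xi_0 .
\]
So on each line parallel to $\mathbf e$, the set excluded by $k$ has length at most $C\eps^{2.3}$.

Under $\mu_K$ the actions are independent exponential variables with means $v_j$. On each line the supremum of their density is at most its total variation. The integral of this variation over all the lines is at most $\sum2|\mathbf e_j|/v_j\lesssim\eps^{-2.26}$, by \eqref{zones}. Thus $\mu_K\{I\in\Xi_n\setminus\Xi_{n+1}\}\le\eps_n^{0.03}$. Put $\Xi_\infty=\bigcap\Xi_n$ and $\mathcal T_0=\{z\in\Pi E:I(z)\in\Xi_\infty\}$. Then
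\be\label{T0}
\mu_K(\Pi\mathcal B\setminus\mathcal T_0)\to0 .
\ee

\step{Step 4: the limit.} Estimate \eqref{flow} with $g=\Gamma_n$ gives $\|\Gamma_{n+1}-\Gamma_n\|\le C\eps_n^{0.2}$ on $D_{n+1}^0$. So $\Gamma_n$ converges uniformly on $\bigcap D_n^0$ to a map $\Gamma$ with $\|\Gamma-\mathrm{id}\|\le CN^{-1/20}$. By \eqref{ratio} this intersection contains $e^{i\ph}\sqrt\xi$ for $\xi\in\Xi_\infty$ and $\ph\in\St$. Put
\[
Z(\ph)=\Gamma(e^{i\ph}\sqrt\xi),\qquad\omega=\lim\nabla h_n(\xi),\qquad\mathcal T=\Gamma(\mathcal T_0).
\]
We have $X_G\circ\Gamma_n=d\Gamma_n(X_{h_n}+X_{P_n})$, and $d\Gamma_nX_{P_n}\to0$ by \eqref{flow} with $f=P_n$. Passing to the limit and using \eqref{gn}, we get (a) and the first part of (b).

\step{Step 5: the measure of $\mathcal T$.} We show that $\Gamma$ moves each action $I_j$ by much less than $v_j$. The use of momentum conservation with a concave weight comes from \cite{Bo2}.

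Let $k\ne0$ have $\mom(k)=0$ and legs $|j_1|\ge|j_2|\ge\cdots$. Since $|j_1|\le\sum_{i\ge2}|j_i|$, concavity gives
\[
\sigma_{j_1}\le\sigma_{j_2}+\theta\sum_{i\ge3,\,|j_i|>J}\sigma_{j_i}+b\Big(\sum_{i\ge3,\,|j_i|\le J}|j_i|\Big)^\theta .
\]
The last term is at most $C+\frac{c_0}2\sum_{i\ge3}\sigma_{j_i}$. Use $R_{n+1,j}\ge\eps_{n+1}$ for the first two legs, and $R_{n+1,j}\ge M_j$ with \eqref{ratio} for the others. This gives
\[
\prod_j(m_j/R_{n+1,j})^{|k_j|}\le C\eps_{n+1}^{-2}\,e^{-2\sigma_{j_1}}\exp\Big(-\frac{c_0}2\sum_{i\ge3}\sigma_{j_i}\Big).
\]
Consider a real orbit of $F_n$, $n\ge-1$. As long as $|z_l|\le m_l$ for all $l$, \eqref{fourier} and \eqref{entropy} imply
\[
|\dot I_j|\le\sum_k|k_j|\,|(F_n)_k|\le CK^3\eps_{n+1}^{-2}\|F_n\|\,v_j .
\]
The sum of the right sides over $n\ge-1$ is at most $\eps_0^{1/2}v_j$, because $2.6-2.02>1/2$. For large $N$ this is less than $\kappa^2e^{-2\sigma_j}$. Starting from $\mathcal T_0$, the condition $|z_l|\le m_l$ therefore persists through all the flows that make up $\Gamma_n$. This completes (b), and shows that
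\[
|I_j\circ\Gamma_n-I_j|\le\eps_0^{1/2}v_j\quad\text{on }\mathcal T_0 .
\]
The map $\Gamma_n$ is injective and preserves volume, and the density of $\mu_K$ is proportional to $\exp(-\sum I_j/v_j)$. Hence $\mu_K(\Gamma_n\mathcal T_0)\ge\exp(-2K\eps_0^{1/2})\,\mu_K(\mathcal T_0)$. Every neighbourhood of the compact set $\mathcal T$ contains $\Gamma_n\mathcal T_0$ for large $n$, so $\mu_K(\mathcal T)$ has the same lower bound. The estimate on the actions also gives $\mu_K(\mathcal T\setminus\Pi\mathcal B)\le4K\eps_0^{1/2}$. With \eqref{T0}, we conclude that $\mu_K(\Pi\mathcal B\setminus\mathcal T)\to0$.

\step{Step 6: the linearized flow.} Let $n$ be the first index with $\eps_n^{-2}\ge2T$; then $\eps_n^{-1}\le T$. For $\ph\in\St$ we have $Z(\ph)=\Gamma_n(y)$ for some $y$ in the closure of $D_{n+1}^1$, hence in $D_n^{-4}$. The ball of radius $\rho_n^2$ about $y$ lies in $D_n^{-3}$.

On $D_n^{-1}$ we have $|\operatorname{Im}\partial_jh_n|\le CK\rho_n$. By \eqref{cauchy}, along the flow of $h_n+P_n$ in real time,
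\[
|\dot I_j|\le\ell_n\eps_n^{4.9},\qquad\Big|\frac{d|z_j|}{d\tau}\Big|+\Big|\frac{d|\zeta_j|}{d\tau}\Big|\le CK\rho_nR_{n,j}.
\]
So this flow maps $D_n^{-3}$ into $D_n^{-1}$ for $|\tau|\le\eps_n^{-2}$. Cauchy's estimate now bounds both $d\Gamma_n(y)$ and $S(\tau,\ph)\,d\Gamma_n(y)$ by $C\rho_n^{-2}$. Since $d\Gamma_n(y)$ is symplectic, its inverse has norm at most $CK^5\rho_n^{-2}$. Thus $\|S\|\le CK^5\eps_n^{-9.4}\le T^{10}$. This proves (c) and Theorem \ref{kam}.\qed

\subsection{Quasi-solutions}

We return to the full chain. Let $Z$ be given by Theorem \ref{kam} and put $U=\Psi\circ Z$. Call a quantity \emph{negligible} if it is $O(e^{-cK^\theta})$ for some $c>0$, uniformly over these tori. Multiplication by $(NT)^C$ preserves this property.

\begin{theorem}\label{shadow}
Let $w$ solve $\dot w=X_H(w)$, possibly with a forcing term that is negligible on bounded subsets of $E$. If $w(0)-U(\ph_0)$ is negligible for some real $\ph_0$, then $w(\tau)-U(\ph_0+\omega\tau)$ is negligible for $|\tau|\le T$.
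\end{theorem}

We shall bound the propagator of the linearization $L=dX_H(U(\ph_0+\omega\tau))$ by constructing a complete family of approximate solutions.

\step{Step 1: the residual.} Let $f:\St\to E_\C$ be holomorphic and bounded by $(NT)^C$, and suppose that
\be\label{equiv}
f(\ph^x)=e^{-2\pi imx}\,\mathsf T_xf(\ph)\quad\text{for some }|m|\le K/2 .
\ee
Then $(1-\Pi)f$ is negligible for real $\ph$. Indeed, the $k$th Fourier coefficient of $f$ in $\ph$ has norm at most $(NT)^Ce^{-c_0|k|_\sigma}$, and it is supported where $\vs j=\mom(k)+m$. So only $|\mom(k)|\ge K/2$ contributes, and \eqref{entropy} applies. The same holds for maps with values in $H^2(\mathbb T)$.

Let $Y=d\Psi^{-1}X_{\tilde H}\circ\Psi$. This is the vector field of $\tilde H\circ\Psi$, so $X_G=\Pi Y$ on $\Pi E_\C$. Both $Y$ and $dY$ are bounded by $N^C$ on $\mathcal N$. Hence
\[
X_{\tilde H}(U)-\omega\cdot\partial_\ph U=d\Psi\,(1-\Pi)Y(Z)
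\]
is negligible. The difference $(X_H-X_{\tilde H})(U)$ involves only the Fourier coefficients of $W'(R)$ at frequencies of modulus at least $N/2$, so it is negligible too. Thus $U(\ph_0+\omega\tau)$ solves the chain up to a negligible residual.

\step{Step 2: low frequencies.} Let $e_\bj$ be a basis vector of $E_\C$ with $|j|\le K/2$. For $|\tau|\le2T$ put
\[
\chi(\tau)=S(\tau,\ph)\,\Pi\,d\Psi(Z(\ph))^{-1}e_\bj,\qquad y(\tau)=d\Psi(Z(\ph+\omega\tau))\,\chi(\tau).
\]
By (c), both are bounded by $N^CT^{10}$ for $\ph\in\St$. They satisfy \eqref{equiv} with $m=\vs j$. Differentiating $X_{\tilde H}\circ\Psi=d\Psi\,Y$ and using $\dot\chi=\Pi\,dY\chi$, we find
\begin{align*}
dX_{\tilde H}(U)y-\dot y&=d^2\Psi[(1-\Pi)Y,\chi]+d\Psi\,(1-\Pi)\,dY\chi,\\
e_\bj-y(0)&=d\Psi\,(1-\Pi)\,d\Psi^{-1}e_\bj .
\end{align*}
For real $\ph$ these terms are negligible by Step 1. So is $(dX_H-dX_{\tilde H})y$, which involves only the high Fourier coefficients of $W''(R)\,dR[y]$. Thus $y$ solves the linearized chain with datum $e_\bj$, up to negligible errors.

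\step{Step 3: high frequencies.} Here resonances cannot be excluded. We use instead the principle, familiar from Krein's stability theory, that modes of the same symplectic signature cannot create an instability.

On the modes of $\Lambda$ we have $dX_H(U(\ph))=i\mathcal D+B(\ph)$, where $\mathcal D=\operatorname{diag}(\vs\Omega_j)$, $\Omega_j=24N^2\lambda_j\ge96N^2|j|$, and, for $\bl=(l,\vs')$,
\[
B_{\bj\bl}=12i\vs\sqrt{\lambda_j\lambda_l}\;\frac1N\sum_nW''(R(x_n))\,e^{-2\pi i(\vs j-\vs'l)x_n}.
\]
The $k$th Fourier coefficient in $\ph$ satisfies $|B^k_{\bj\bl}|\le C|jl|^{1/2}e^{-c_0|k|_\sigma}$. It vanishes unless
\be\label{select}
\vs j-\vs'l\equiv\mom(k)\pmod N,
\ee
and this condition implies $\big||j|-|l|\big|\le|\mom(k)|$.

The matrix functions that obey the selection rule \eqref{select} form a Banach algebra, with norm
\[
|A|=\sum_ke^{c_0|k|_\sigma/2}\|A^k\|_{\ell^2\to\ell^2}.
\]
Each $A^k$ has at most two entries in any row or column, so its norm is comparable to its largest entry. With $\Delta=\operatorname{diag}(|j|)$ we have $|B\Delta^{-1}|+|\Delta^{-1}B|\le C$.

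Divide the indices into three groups:
\[
\mathcal I_0=\{|j|\le K/4\},\qquad\mathcal I_\pm=\{|j|>K/4,\ \vs=\pm\}.
\]
Write $A^{\rm d}$ for the block diagonal part of $A$. Call $k$ \emph{short} if $\sum|j|^3|k_j|\le\sqrt K$. Every other $k$ has $|k|_\sigma\ge bK^{\theta/6}$. For short $k$, property (a) gives $\omega\cdot k=48\pi N^2m+O(\sqrt K)$ with an integer $|m|\le\sqrt K$.

Let $k$ be short, and let $\bj,\bl$ satisfy \eqref{select} and lie in different groups. We claim that
\be\label{big}
|\omega\cdot k-\vs\Omega_j+\vs'\Omega_l|\ge c\max(|j|,|l|)^2 .
\ee
If $\vs\ne\vs'$, the term $\Omega_j+\Omega_l$ dominates. If $\vs=\vs'$, then $|j|\ne|l|$ and both equal $K/4+O(\sqrt K)$. By \eqref{disp} the divisor is then
\[
48\pi N^2m'\pm8\pi^3(|j|^3-|l|^3)+O(\sqrt K),\qquad m'\in\Z .
\]
The middle term has modulus between $cK^2$ and $CK^3\ll N^2$, which proves the claim.

Let $\mathcal G$ be the map that divides these entries by $i(\omega\cdot k-\vs\Omega_j+\vs'\Omega_l)$ and sets all other entries to zero. Put $|\Theta|_*=|\Delta\Theta|+|\Theta\Delta|$. By \eqref{big},
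\[
|\mathcal GB|_*\le C,\qquad|\mathcal GA|_*\le C|A|/K .
\]
Let $Q=(B+B\Theta)^{\rm d}$. On a ball $|\Theta|_*\le C$, the map $\Theta\mapsto B\Theta-\Theta Q$ is bounded and Lipschitz from $|\cdot|_*$ to $|\cdot|$, uniformly in $N$. So
\[
\Theta=\mathcal G(B+B\Theta-\Theta Q)
\]
has a solution by contraction, and $|\Theta|\le C/K$. For this solution,
\[
(i\mathcal D+B)(1+\Theta)-\omega\cdot\partial_\ph\Theta-(1+\Theta)(i\mathcal D+Q)
\]
consists of the off-diagonal entries of $B+B\Theta-\Theta Q$ for which $k$ is not short. For real $\ph$ its norm is therefore at most $\epsilon=e^{-cK^{\theta/6}}$. Note that $(NT)^C\epsilon\to0$.

Let $\dot v=(i\mathcal D+Q)v$ along $\ph=\ph_0+\omega\tau$, with $v$ supported in $\mathcal I_+$ or in $\mathcal I_-$. Then $y=(1+\Theta)v$ satisfies $|\dot y-Ly|_2\le\epsilon|v|_2$. The equation $\dot y=Ly$ preserves the form $[y]=\sum\vs|y_\bj|^2$, because $L$ is $i\operatorname{diag}(\vs)$ times a Hermitian matrix. For our $y$ we thus have
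\[
\big|[y]\big|=(1+O(1/K))\,|v|_2^2,\qquad\Big|\frac d{d\tau}[y]\Big|\le C\epsilon|v|_2^2 .
\]
Hence $|v|_2$ at most doubles during a time $2T$.

\step{Step 4: the propagator.} At any time $s$, a vector of $E_\C$ is the sum of a frozen part and of $(1+\Theta)(v_0+v_++v_-)$, with $v_0,v_\pm$ supported in $\mathcal I_0,\mathcal I_\pm$. The frozen part is a constant solution. The vector $(1+\Theta)v_0$ is supported in $|j|\le K/2$, and we propagate it by Step 2. We propagate the other two terms by Step 3. For $|\tau|,|s|\le T$ this defines operators $\mathcal S(\tau,s)$ on $E_\C$ with
\[
\|\mathcal S\|\le N^CT^{10},\qquad\|\mathcal S(s,s)-1\|+\|(\partial_\tau-L)\mathcal S\|\le N^C\epsilon .
\]
The exact propagator $\mathcal U$ satisfies
\[
\mathcal S(\tau,s)=\mathcal U(\tau,s)\mathcal S(s,s)+\int_s^\tau\mathcal U(\tau,s')\,(\partial_{s'}-L)\mathcal S(s',s)\,ds' .
\]
It follows that $\sup\|\mathcal U\|\le2\sup\|\mathcal S\|\le T^{11}$.

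Finally let $y=w-U(\ph_0+\omega\tau)$. While $\|y\|\le1$, we have $\|\dot y-Ly\|\le\epsilon'+N^C\|y\|^2$ and $\|y(0)\|\le\epsilon'$, with $\epsilon'$ negligible. Duhamel's formula gives $\sup\|y\|\le2T^{12}(\epsilon'+N^C\sup\|y\|^2)$. By continuity, $\|y\|\le4T^{12}\epsilon'$ for $|\tau|\le T$. This proves Theorem \ref{shadow}.\qed

\subsection{Metastability}\label{end}

\begin{proof}[Proof of Theorems \ref{main} and \ref{qp}]
The pair $(u^+,u^-)$ has coordinates
\[
w_j^0=(2\pi|j|)^{-1/2}\big(\hat\alpha_j+\sgn(j)\hat\beta_j\big).
\]
The law of $w^0$ is a translate of $\mu$ by a vector of $\mathcal H$, so it is equivalent to $\mu$. By Lemma \ref{gauss}, the law of $z^0=\Phi(w^0)$ is absolutely continuous with respect to $\mu$. We discard the event $\|w^0\|_\X>K$, whose probability tends to zero.

Define $w^N$ by
\[
w_j^N=\lambda_j^{-1/2}\big(e^{-i\pi j/N}\hat\alpha_j+\sgn(j)\hat\beta_j\big)\ \text{ for }|j|\le K,\qquad w_j^N=w_j^0\ \text{ for }|j|>K .
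\]
Subtract the means from the samples \eqref{data}, and let $w(0)$ be the amplitudes of the result, extended by zero outside $\Lambda$. The vector $w(0)-w^N$ and the two means involve only Fourier coefficients of $\alpha,\beta$ beyond $K$. They are therefore negligible. The means are conserved; that of $p$ drops out of the equations, and that of $r$ adds a negligible forcing term to $\dot w=X_H(w)$.

The map $w^0\mapsto w^N$ acts on each of the first $K$ pairs $(w_j,w_{-j})$ by a real linear map $\mathrm{id}+O(K/N)$. Hence $\|w^N-w^0\|\le N^{-1/2}$. Also, the relative entropy of the two Gaussian laws is $O(K^3/N^2)$. So the law of $z^N=\Phi(w^N)$ converges in total variation to that of $z^0$.

The interiors of the sets $\mathcal B$ cover the nondegenerate points of the separable space $\X$. We can therefore choose finitely many of them, independently of $N$, whose union contains $z^0$ with probability at least $1-\eta/2$. For each of them, $\mu\{z\in\mathcal B:\Pi z\notin\mathcal T\}\to0$ by Theorem \ref{kam}. By absolute continuity and convergence in total variation, for large $N$ the following has probability at least $1-\eta$: for one of these sets, $z^N\in\mathcal B$ and $\Pi z^N=Z(\ph_0)\in\mathcal T$. We work on this event.

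The set $\mathcal B$ is relatively compact in $E$, and $\Phi,\Psi$ are Lipschitz near compact sets. Since $(1-\Pi)z^N$ is negligible, so is $w(0)-U(\ph_0)$. Theorem \ref{shadow} gives
\be\label{final}
\|w(\tau)-U(\ph_0+\omega\tau)\|\le e^{-cK^\theta}\qquad(|\tau|\le T).
\ee
We have $K^{\theta/7}\ge N^a$, so this proves the quasi-periodic approximation.

The set $\{|z_j|\le m_j\}$ is compact in $\X_{b''}$ for $b'<b''<b$. By (b) and Lemma \ref{gauss}, $|U_j|\le Ce^{-b''|j|^\theta}$. Since $E_j\le CN^{-3}|j|(|w_j|^2+|w_{-j}|^2)$ for $j\ne0$, and $E_0$ is negligible, \eqref{final} gives \eqref{packet}.

For $|j|>K$ put $\omega_j=\partial_jh_0(I(z^0))$. By (b) we have $\|z^0-e^{i\ph_0}\sqrt\xi\|\le CN^{-1/20}$. Together with (a) and (B3), this gives the formula for the frequencies. It also gives
\[
\|w(\tau)-\Psi(e^{i\omega\tau}z^0)\|\le CN^{-1/20}.
\]
The pair of potentials $\Psi(e^{i\omega\tau}z^0)$ is $(u_t^+,u_t^-)$. For bounded $w\in E$, the numbers $N^2(r_n\pm p_n)$ differ by $O(1/N)$ from the values at $n/N$ of the two potentials of $w$, because $\sum|j|^{3/2}|w_j|\le C\|w\|$. This proves \eqref{iso}.
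\end{proof}

\begin{proof}[Proof of Corollary \ref{rec}]
The point $z^0$ lies within $CN^{-1/2}$ of a fixed compact, rotation invariant subset of $E$. So there are $J'$ and $\delta'>0$, independent of $N$, such that the required inequality holds whenever $\operatorname{dist}(\omega_j\tau,2\pi\Z)\le\delta'$ for all $|j|\le J'$. Cover the torus of dimension $2J'$ by a fixed number $1/c$ of closed cells of diameter $\delta'$. The set of $t\in[0,t_*]$ at which $(\omega_j\tau)_{|j|\le J'}$ lies in a given cell has measure at least $ct_*$ for one of the cells. Subtracting from this set its least element gives a set of return times of the same measure.
\end{proof}

\end{document}
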